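\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}_2}
\renewcommand{\P}{\operatorname{\mathbb{P}}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Enc}{\operatorname{Enc}}
\newcommand{\DQC}{\mathsf{DQC1}}
\newcommand{\PH}{\mathsf{PH}}
\newcommand{\BQP}{\mathsf{BQP}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\Pc}{\mathsf{P}}

\title{One Clean Qubit Beyond the Polynomial Hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Imagine a quantum computer in which one qubit can be initialized and all
the others start out completely random. Can it solve a problem that lies
outside the polynomial hierarchy? We prove that, relative to a classical
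oracle, it can. The problem is {\em cyclic Forrelation}: estimate the
normalized trace of an alternating product of Hadamard transforms and
diagonal sign matrices. As soon as the number of factors tends to
infinity, however slowly, no circuit of constant depth and quasipolynomial
size can tell a trace near $1$ from a trace near $-1$. It follows that
there is an oracle relative to which $\DQC\not\subseteq\PH$, and even one
relative to which $\Pc=\NP$ while $\DQC\not\subseteq\Pc$. This extends the
Raz--Tal separation of $\BQP$ from $\PH$ to a model that provably cannot
solve the problem of Raz and Tal. The proof rests on a randomized encoding
of Boolean functions that hides the function from shallow circuits, but
lets a quantum circuit apply it as a phase without any clean workspace.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

Suppose a quantum circuit of polynomial size is applied to the state
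\[
|0\rangle\langle 0|\otimes I/2^{m},
\]
and the first qubit is then measured. This is the one-clean-qubit model of
Knill and Laflamme \cite{KL}, an idealization of computing with highly
mixed states. The problems it decides with bounded error form the class
$\DQC$. The model cannot prepare a chosen input string and has no blank
workspace. It can nevertheless estimate the normalized trace of a quantum
circuit, a task for which no efficient classical algorithm is known. How
far beyond classical computation does this take it?

For general quantum computers, a very strong answer is available in the
oracle setting. Raz and Tal \cite{RT} gave an oracle relative to which
$\BQP$ is not contained in the polynomial hierarchy $\PH$. Their problem,
Forrelation, needs so little of a quantum computer that the separation has
been carried over to restricted models such as $\frac12\BQP$ \cite{JM} and
$\mathsf{IQP}$ \cite{BC}. To our knowledge, the corresponding question for
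$\DQC$ has remained open:
\begin{quote}
Is there a classical oracle $O$ with $\DQC^O\not\subseteq\PH^O$?
\end{quote}

\subsection{The message}

The answer is yes, and the separating problem is the basic trace problem
of the model. Let $H$ be the Hadamard transform on $m$ qubits. For
$f:\F^m\to\F$, let $D_f$ be the diagonal matrix with entries
$(-1)^{f(z)}$. The {\em cyclic Forrelation} \cite{JLSWZ,ZS} of $k$ such
functions is
\begin{equation}\label{eq:phi}
\Phi(f_1,\dots,f_k)=2^{-m}\Tr\bigl(D_{f_1}H\,D_{f_2}H\cdots D_{f_k}H\bigr)
\in[-1,1].
\end{equation}
With one clean qubit and $2k$ oracle calls, one can produce a bit that
equals $1$ with probability $(1-\Phi)/2$. We will see that the polynomial
hierarchy cannot determine the sign of $\Phi$, even when $|\Phi|$ is
promised to be close to one.

\subsection{What stands in the way?}

Two limitations of the model rule out the known routes to such a result.
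First, Girish \cite{Girish} proved that Forrelation requires exponentially
many $\DQC$ queries. So the problem of Raz and Tal is unavailable.

Second, a one-clean-qubit algorithm is almost blind to any single oracle
bit. Changing one value of one function moves $\Phi$ by at most $2^{1-m}$,
and Shao \cite{Shao} proves a bound of this kind for every $\DQC$ query
algorithm. Yes-instances and no-instances must therefore differ in a
noticeable fraction of their bits. Lower bounds by random restrictions
work in the opposite regime, since they fix all but a tiny fraction of the
input while leaving the answer undetermined. For instance, in the variant
of recursive Fourier sampling that Mantri \cite{Mantri} places outside
$\PH$, one oracle bit flips the answer. That problem cannot be solved
efficiently with one clean qubit.

\subsection{Main result}

Below, a {\em circuit} is a classical circuit with AND and OR gates of
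unbounded fan-in. NOT gates count toward neither size nor depth. Its input
is the list of truth tables of $f_1,\dots,f_k$. Logarithms are in base two.

\begin{theorem}\label{thm:main}
There is a numerical constant $n_0$ with the following property. Let
$n\ge n_0$ be even, let $1\le h\le\log n$ be an integer, and put
\[
m=nh,\qquad k=4(h+2)(3^{h+2}-7).
\]
Then there are distributions $\mu_0,\mu_1$ on $k$-tuples of functions
$\F^m\to\F$ such that:
\begin{enumerate}
\item[(a)] $\E_{\mu_0}\Phi\ge 1-1/n$ and $\E_{\mu_1}\Phi\le -1+1/n$;
\item[(b)] every circuit $C$ of depth $d$ and size $S$ with
\begin{equation}\label{eq:size}
3(d+1)\le h\qquad\text{and}\qquad \log S\le n^{h/(4(d+1))}
\end{equation}
satisfies $|\P_{\mu_0}(C=1)-\P_{\mu_1}(C=1)|\le 2^{-n}$.
\end{enumerate}
\end{theorem}

The input has $k2^m$ bits, so quasipolynomial size means
$\log S\le n^{O(1)}$. For any fixed depth and any fixed exponent in this
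bound, condition \eqref{eq:size} holds once $h$ exceeds a constant. Thus a
constant number of functions defeats each fixed class of such circuits,
and letting $h\to\infty$ defeats them all. At the other extreme,
$h=\lfloor\log n\rfloor$ gives $k\le n^2$ and excludes quasipolynomial
circuits of every depth $o(\log n)$.

\subsection{Connections with prior work and innovations}

Classical simulation of the one-clean-qubit model with multiplicative
error would collapse $\PH$ \cite{MFF,FKMNTT}. Those results concern
sampling and do not bear on bounded-error decision problems. In the query
setting, Shepherd \cite{Shepherd} proved an exponential deterministic lower
bound for a trace problem. The strongest previous classical lower bounds
are those of Zhang and Shao \cite{ZS}: for $k\ge4$, estimating
\eqref{eq:phi} takes $\Omega(2^{m/4})$ adaptive randomized queries, and
more without adaptivity. Their instances hide shifts and a subspace, which
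have short descriptions that a nondeterministic machine can guess.

The algebraic identity behind our algorithm is the one in the hidden-shift
instances of \cite{ZS}, and it goes back to Bernstein and Vazirani
\cite{BV}: the Hadamard transform conjugates a linear phase into a
translation. Hiding the phase recursively is the idea of recursive Fourier
sampling \cite{BV}.

The closest lower bound is Mantri's \cite{Mantri}. He proves a switching
theorem for recursively addressed tables, in which the fixed bits
determine the positions of the free ones. He studies the first satisfied
term of a DNF and spends several levels of recursion on each switching
step. The principle of trading levels of a tall recursion for layers of a
circuit goes back to Aiello, Goldwasser and H{\aa}stad \cite{AGH}. Our
Section~\ref{sec:proofs} shares this outline. The estimates are different,
because we need to allow arbitrary encodings of the addresses and need an
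advantage below $2^{-m}$. Where \cite{Mantri} uses a rank argument for
low-degree codes, we add a little noise and use the count of useful
indices of Lovett, Wu and Zhang \cite{LWZ}. We combine it with Kelley's
form \cite{Kelley} of Razborov's proof \cite{Razborov} of H{\aa}stad's
switching lemma \cite{Hastad}. Both tools are proved here in the form we
need.

The main new ingredient is the encoding of Section~\ref{sec:encoding},
which reconciles the two regimes described above. It packs $2^m$ recursive
instances, one for each value of a function, into a few shared arrays of
$2^m$ bits. The quantum circuit decodes all of them at once, in place. For
the lower bound we change one value at a time. Random pads, themselves
encoded recursively, ensure that each value stays hidden even from a
circuit that is told all the others.

\subsection{Implications for oracle separations}

Recall that $\mathcal L\in\DQC^O$ if a polynomial-time uniform family of
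one-clean-qubit circuits decides $\mathcal L$ with bounded error, using
the standard gates $|y,t\rangle\mapsto|y,t+O(y)\rangle$. Some definitions
also allow repeated runs, classical oracle queries or logarithmically many
clean qubits. We need none of these.

\begin{theorem}\label{thm:oracle}
There is an oracle $O:\{0,1\}^*\to\{0,1\}$ such that
\[
\Pc^O=\NP^O=\PH^O\qquad\text{and}\qquad \DQC^O\not\subseteq\PH^O .
\]
More precisely, let $h(n)\to\infty$ be any integer function computable in
time polynomial in $n$, with $1\le h(n)\le\log n$ for $n\ge2$. Then $O$ can
be chosen so that some unary language outside $\PH^O$ is decided with error
at most $1/4$ by a single run of a one-clean-qubit circuit making
$O(h(n)3^{h(n)})$ queries on input $1^n$.
\end{theorem}

In particular, the number of queries may grow as slowly as we like. Also,
no relativizing argument can simulate one clean qubit in classical
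polynomial time, even under the assumption $\Pc=\NP$. For $\BQP$, this last
statement is due to Aaronson, Ingram and Kretschmer \cite{AIK}.

\subsection{Notation}

Throughout, $n$ is even and sufficiently large, and
\[
V=\F^n,\qquad N=2^n,\qquad r=4(h+2),\qquad \eta=n^{-3}.
\]
We identify $\F^m$ with $V^h$ and write its points as
$z=(z_0,\dots,z_{h-1})$. An {\em array} is a function $V^h\to\F$. A
{\em $j$-line} is a set of $N$ points obtained by fixing all coordinates
except $z_j$. Bits are added modulo two.

A {\em noise symbol} equals $0$ or $1$ with probability $\eta/2$ each, and
$*$ otherwise. Applying it to a bit leaves the bit unchanged if the symbol
is $*$, and overwrites the bit with the symbol otherwise. We write
$\mathcal N(a)$ for the result of applying a fresh independent noise symbol
to each entry of an array $a$.

A {\em term} is a conjunction of literals on distinct variables, and its
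{\em width} is the number of literals. A {\em list} is a finite sequence of
terms, possibly with repetitions. On an input $x$, a list {\em selects} the
first term that $x$ satisfies, if there is one. The width of a list or of
a DNF is the largest width of its terms.

\subsection{Organization of the paper}

Section~\ref{sec:arch} constructs $\mu_0$ and $\mu_1$, and reduces
Theorem~\ref{thm:main}(b) to two key lemmas. These are proved in
Section~\ref{sec:proofs}. Section~\ref{sec:alg} gives the quantum algorithm
and proves Theorem~\ref{thm:main}(a); it can be read right after
Section~\ref{sec:encoding}. Section~\ref{sec:disc} discusses remaining
questions. Theorem~\ref{thm:oracle} is deduced in the Appendix.

\section{Architecture of the Proof}\label{sec:arch}

\subsection{An encoding of arrays}\label{sec:encoding}

We define a random string $\Enc(\beta)$ for each array $\beta$. It is built
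from arrays $a_\omega$, where a {\em label $\omega$ of level $j$} is an
element of $\{1,\dots,r\}\times\{0,1\}^j$ and $0\le j\le h$.

At level $0$, choose $a_1,\dots,a_r$ uniformly subject to
$a_1+\dots+a_r=\beta$. Then, for $j=0,\dots,h-1$ and each label $\omega$ of
level $j$, do the following with fresh randomness.
\begin{enumerate}
\item Choose a uniform array $\kappa_\omega$, the {\em pad}. For each
$j$-line choose an independent uniform {\em shift} in $V$, and let
$s_\omega(z)$ be the shift of the $j$-line through $z$.
\item Let $\pi_\omega$ be the involution of $V^h$ that adds $s_\omega(z)$
to the coordinate $z_j$. Let
$\lambda_\omega(z)=\langle s_\omega(z),z_j\rangle\in\F$.
\item Set
\begin{equation}\label{eq:enc}
g_\omega=(a_\omega+\kappa_\omega)\circ\pi_\omega,\qquad
a_{\omega0}=\mathcal N(\kappa_\omega),\qquad
a_{\omega1}=\mathcal N(\lambda_\omega).
\end{equation}
\end{enumerate}
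The string $\Enc(\beta)$ consists of the arrays $g_\omega$ at levels
$0,\dots,h-1$ and the arrays $a_\omega$ at level $h$. In words, each array
is padded, shifted along lines and published. The pad and the Hadamard
codewords of the shifts are then encoded in the same way along the next
direction.

The next two theorems say that $\Enc(\beta)$ can be decoded by a product of
the form \eqref{eq:phi}, and that it hides $\beta$ from circuits. By a
{\em word of length $k$} we mean a product $D_{f_1}H\cdots D_{f_k}H$ in
which each value $f_i(z)$ is either a constant or a specified bit of
$\Enc(\beta)$. The specification depends only on $n$ and $h$.

\begin{theorem}\label{thm:decode}
There is a word $U$ of length $k=r(3^{h+2}-7)$ such that, for every array
$\beta$,
\[
\E\bigl|2^{-m}\Tr U-2^{-m}\Tr D_\beta\bigr|\le 1/n .
\]
\end{theorem}

\begin{theorem}\label{thm:hide}
If $C$ obeys \eqref{eq:size}, then for any two arrays $\beta,\beta'$,
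\[
\bigl|\P(C(\Enc(\beta))=1)-\P(C(\Enc(\beta'))=1)\bigr|\le 3N^{-2}.
\]
\end{theorem}

These imply Theorem~\ref{thm:main}. Let $\mu_b$ be the law of the tuple
$(f_1,\dots,f_k)$ in the word $U$ when $\beta$ is the constant array $b$.
Part (a) holds because $D_\beta=(-1)^bI$. A circuit on $(f_1,\dots,f_k)$ is
also a circuit on $\Enc(\beta)$ of the same depth and size, which gives
part (b).

\subsection{Localization}

Theorem~\ref{thm:hide} is proved by changing $\beta$ one entry at a time.
The part of the encoding that concerns a single entry has a simple
structure, in which linear algebra no longer plays a role.

\begin{definition}\label{def:forest}
An $(\ell,A)$-forest, $\ell\ge1$, is a finite rooted forest with roots at
depth $0$ and all leaves at depth $\ell$, together with the following data.
Each internal node $v$ owns a set $T_v$ of $A$ Boolean variables, its
{\em table}, and each leaf owns one variable. No variable has two owners.
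Each child $v'$ of a node $v$ comes with an arbitrary function
$\gamma_{v'}:T_v\times\F^{T_v}\to\F$.

The associated experiment draws, all independently,
\begin{itemize}
\item a uniform {\em value} $b_v\in\F$ for each root $v$;
\item a uniform {\em pointer} $\sigma_v\in T_v$ and a uniform string
$u_v\in\F^{T_v}$ for each internal node $v$;
\item a noise symbol $\nu_v$ for each node $v$ that is not a root.
\end{itemize}
The value $b_{v'}$ of a child $v'$ of $v$ is obtained by applying
$\nu_{v'}$ to $\gamma_{v'}(\sigma_v,u_v)$. The {\em visible string} $x$
assigns $b_v$ to the variable of each leaf $v$, and
\begin{equation}\label{eq:table}
x|_{T_v}=u_v+b_v\mathbf 1_{\sigma_v}
\end{equation}
to each table, where $\mathbf 1_{\sigma}$ is the indicator vector of
$\sigma$. The variables $\sigma_v$ and the leaf variables are called
{\em marked}. The {\em target} is
$\chi=\prod_{v\text{ a root}}(-1)^{b_v}$.
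\end{definition}

The depth of a variable is the depth of its owner. Note that $b_v$ enters
$x$ only through the marked variable of $v$. The children of $v$ may reveal
everything about $(\sigma_v,u_v)$, but their values do not depend on $b_v$.

\begin{lemma}\label{lem:local}
Fix $z^*\in V^h$ and the entries of $\beta$ away from $z^*$, and let
$\beta(z^*)$ be a uniform bit. One can condition on part of the randomness
of the encoding so that, for every outcome of this part, $\Enc(\beta)$
consists of constants and the visible string of an $(h,N)$-forest with $r$
roots, whose target is $(-1)^{\beta(z^*)}$.
\end{lemma}

\begin{proof}
For $\omega$ of level $j$, call the pair $(\omega,z)$ {\em live} if
$z_i=z_i^*$ for all $i\ge j$. The live pairs will be the nodes at depth $j$,
with values $a_\omega(z)$. For $j<h$, a $j$-line contains at most one point
$z$ with $(\omega,z)$ live; if it contains one, we call it a live line of
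$\omega$. The children of $(\omega,z)$ are the pairs $(\omega0,y)$ and
$(\omega1,y)$ with $y$ on the $j$-line through $z$. Every live pair of
level $j+1$ is a child of exactly one live pair of level $j$.

Condition on the entries $a_i(z)$ with $1\le i\le r$ and $z\ne z^*$, on the
pads and shifts of all lines that are not live, and on the noise symbols of
all pairs that are not live. By \eqref{eq:enc}, this fixes $a_\omega(z)$
for every pair that is not live. It also fixes $g_\omega$ on every line
that is not live. The root values $a_1(z^*),\dots,a_r(z^*)$ remain
independent and uniform, and their sum is $\beta(z^*)$.

Let $v=(\omega,z)$ be live of level $j<h$, and let $L$ be the $j$-line
through $z$. Take as $T_v$ the bits of $g_\omega$ on $L$, which we identify
with the points of $L$. Let $a^\circ:L\to\F$ vanish at $z$ and agree with
$a_\omega$ elsewhere on $L$. This function has been fixed. Put
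\[
\sigma_v=\pi_\omega(z),\qquad
u_v=(a^\circ+\kappa_\omega|_L)\circ\pi_\omega|_L .
\]
Then $g_\omega|_L=u_v+a_\omega(z)\mathbf 1_{\sigma_v}$, which is
\eqref{eq:table}. The map
$(s_\omega(z),\kappa_\omega|_L)\mapsto(\sigma_v,u_v)$ is a fixed bijection.
Hence the pairs $(\sigma_v,u_v)$ are uniform, and independent of one
another, of the root values and of the remaining noise symbols. Moreover,
$\kappa_\omega(y)$ and $\lambda_\omega(y)$ for $y\in L$ are functions of
$(\sigma_v,u_v)$. These are the functions $\gamma_{v'}$. Finally, the
values at level $h$ are published, so they are the leaf variables.
\end{proof}

\begin{theorem}\label{thm:forest}
For every $(h,N)$-forest with $r$ roots and every circuit $C$ obeying
\eqref{eq:size},
\[
\bigl|\E[\chi\,(-1)^{C(x)}]\bigr|\le 3N^{-h-2}.
\]
\end{theorem}

Theorem~\ref{thm:hide} follows. If two arrays differ only at $z^*$, the
difference of the two acceptance probabilities is, up to sign,
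$\E[(-1)^{\beta(z^*)+C(\Enc(\beta))}]$ with $\beta(z^*)$ uniform. By
Lemma~\ref{lem:local} and Theorem~\ref{thm:forest}, this is at most
$3N^{-h-2}$ in absolute value. Any two arrays are joined by at most $N^h$
such steps.

\subsection{Cutting a forest}\label{sec:cut}

Fix $d$ and $S$ obeying \eqref{eq:size}, and set
\[
c=\Bigl\lfloor\frac h{d+1}\Bigr\rfloor\ge3,\qquad
w=\lceil n^{2c/5}\rceil,\qquad q=\lceil\sqrt n\,\rceil,\qquad
\theta=\frac{2ew\,(2/\eta)^q}{\sqrt N}.
\]
Let $p$ be the largest power of $1/2$ not exceeding $(32w)^{-2}$. For
$n\ge n_0$ we have
\begin{equation}\label{eq:params}
w\ge\max\{\log S,\ n(h+2)\},\qquad 2w<q^c,\qquad
\theta\le N^{-1/4}\le p,\qquad p^dN\ge\sqrt N .
\end{equation}
Indeed, $h/(d+1)<c+1\le4c/3$ gives $\log S\le n^{c/3}$, and $c\ge3$ gives
$w\ge n^{6/5}$ and $q^c/w\ge n^{3/10}/2$. Since $c,d\le\log n$, we also have
$\log(1/p)=O(\log^2n)$ and $\log\theta=-n/2+O(\sqrt n\log n)$, with
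absolute implied constants.

Consider an $(\ell+c,A)$-forest, where $\ell\ge1$ and $pA$ is an integer.
For each node $v$ at depth less than $\ell$, we may draw the pointer in two
stages: first a uniform subset $T'_v\subseteq T_v$ of size $pA$, then a
uniform $\sigma_v\in T'_v$. The {\em cut} $R$ reveals
\begin{itemize}
\item $T'_v$ and the restriction of $u_v$ to $T_v\setminus T'_v$, for $v$ at
depth less than $\ell$;
\item $\sigma_v$ and $u_v$, for internal nodes $v$ at depth at least $\ell$;
\item $\nu_v$, for $v$ at depth greater than $\ell$.
\end{itemize}
It determines every visible variable outside the set of {\em free}
variables
\[
F=\bigcup_{\mathrm{depth}(v)<\ell}T'_v\ \cup\
\{\sigma_v:\mathrm{depth}(v)=\ell\}.
\]
Conditionally on $R$, the free variables form the visible string of an
$(\ell,pA)$-forest with the same roots and target. Its tables are the sets
$T'_v$, and its functions $\gamma_{v'}$ are obtained by substituting the
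revealed bits. The free variable of a node $v$ at depth $\ell$ equals
$b_v+u_v(\sigma_v)$, so it is the new leaf variable up to a known negation.

\subsection{Key lemmas}

A cut is not an ordinary random restriction, because the bits that it fixes
may spell out which variables at depth $\ell$ are free. The first lemma
says that narrow lists cannot exploit this.

\begin{lemma}\label{lem:find}
Consider an $(\ell,A)$-forest with $\ell\ge c$ and $A\ge\sqrt N$. Let
$t\ge1$ be an integer, and fix a list of width at most $2wt$. The
probability that the list selects, on the visible string, a term containing
at least $t$ marked variables of depth $0$ is at most $2\theta^t$.
\end{lemma}

The second is a switching lemma for cuts.

\begin{lemma}\label{lem:switch}
Consider an $(\ell+c,A)$-forest with $\ell\ge1$, $A\ge\sqrt N$ and $pA$ an
integer. Let $\varphi$ be a DNF of width at most $w$. With probability at
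least $1-4^{-w}$, the restriction of $\varphi$ by the cut has a decision
tree of depth at most $w$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:forest}]
Apply $d$ cuts in succession. After $i$ cuts we have an
$(h-ic,p^iN)$-forest. For $i\le d$, its height is at least $c$, and by
\eqref{eq:params} its table size is a power of two that is at least
$\sqrt N$.

Say that a gate is in layer $i$ if the longest path to it from an input
passes through $i$ AND or OR gates, including itself. Suppose that after
$i-1$ cuts, every gate below layer $i$ has a decision tree of depth at most
$w$. Then each gate in layer $i$, or its negation, is a DNF of width at
most $w$, and Lemma~\ref{lem:switch} applies to it at the next cut. Each
gate is treated once. So, except with probability $S4^{-w}$, the circuit
becomes a decision tree of depth at most $w$ after $d$ cuts.

Condition on cuts for which this happens. Let $B$ be the event that the
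tree queries the marked variables of all $r$ roots. The paths of the tree
form a list of width at most $w$, so $\P(B)\le2\theta^r$ by
Lemma~\ref{lem:find}. Outside $B$, flip the value of the first root whose
marked variable is not queried. This changes $x$ only in that variable, so
the path taken by the tree is unchanged, while $\chi$ changes sign. The
flip is thus a measure-preserving involution of the complement of $B$, and
this complement contributes zero to $\E[\chi(-1)^{C(x)}]$. Using
\eqref{eq:params},
\[
\bigl|\E[\chi(-1)^{C(x)}]\bigr|\le S4^{-w}+2\theta^r
\le 2^{-w}+2N^{-r/4}\le 3N^{-h-2}.\qedhere
\]
\end{proof}

\section{Proofs of the Key Lemmas}\label{sec:proofs}

\subsection{Preliminaries}

The noise in the encoding is there for the sake of the next lemma, which is
a form of the useful-index bound of \cite{LWZ}. Consider a list in
variables $y_1,y_2,\dots$, and a vector $\nu$ of independent noise symbols,
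one for each variable. View $\nu$ as a partial assignment that leaves the
starred variables unset. A position in the list is {\em useful} for $\nu$
if the list selects it on at least one full assignment extending $\nu$.

\begin{lemma}\label{lem:useful}
If the list has width at most $W$, the expected number of useful positions
is at most $(2/\eta)^W$.
\end{lemma}

\begin{proof}
Let $\tau_i$ be the $i$th term. Say that a partial assignment {\em forces}
a term if it sets all of its literals to true. Let $E_i$ be the set of
partial assignments that force $\tau_i$ and no earlier term. These sets are
disjoint. Let $\nu^i$ be $\nu$ with the variables of $\tau_i$ overwritten
so as to force $\tau_i$. If position $i$ is selected on an extension $y$ of
$\nu$, then $y$ also extends $\nu^i$, and therefore $\nu^i\in E_i$.

Now $\nu\in E_i$ exactly when $\nu$ forces $\tau_i$ and $\nu^i\in E_i$.
These two events involve disjoint sets of coordinates of $\nu$. Hence
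\[
\P(\nu\in E_i)\ge(\eta/2)^W\,\P(\nu^i\in E_i)
\ge(\eta/2)^W\,\P(i\text{ is useful}).
\]
Summing over $i$ proves the claim.
\end{proof}

\subsection{Proof of Lemma \ref{lem:find}}

Let $X_j$ be the number of marked variables of depth $j$ in the selected
term, with $X_j=0$ if no term is selected. The idea is that a list cannot
find many marked variables at one depth without using $q$ times as many at
the next. Put $t_j=q^jt$. We claim that for $0\le j<c$,
\begin{equation}\label{eq:step}
\P(X_j\ge t_j,\ X_{j+1}<t_{j+1})\le\theta^{t_j}.
\end{equation}

\paragraph{A change of variables.} For each node $v$ at depth $j$, replace
$u_v$ by the visible table $x|_{T_v}=u_v+b_v\mathbf 1_{\sigma_v}$. The
vectors $b_v\mathbf 1_{\sigma_v}$ do not depend on the strings $u$ at depth
$j$. So after this replacement, the basic variables of the experiment are
still independent and have the same laws. Condition on all of them except
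\[
\sigma=(\sigma_v)_{\mathrm{depth}(v)=j}\qquad\text{and}\qquad
\nu=(\nu_v)_{\mathrm{depth}(v)=j+1}.
\]
All visible variables of depth at most $j$ or at least $j+2$ are now
constants. At depth $j+1$, the set of marked variables is known, and the
unmarked variables are constants. Let $y=(b_v)_{\mathrm{depth}(v)=j+1}$.
The marked variable of a node $v$ at depth $j+1$ is $y_v$ up to a known
negation. The vector $y$ may depend on $\sigma$ in a complicated way, but
it always extends the partial assignment $\nu$.

\paragraph{Proof of \eqref{eq:step}.} Delete from the list each term that
is falsified by the constants, and each term with at least $t_{j+1}$ marked
variables of depth $j+1$. Substituting the constants in the remaining terms
gives a fixed list in $y$ of width at most $qt_j$. On the event in
\eqref{eq:step}, the selected term survives the deletion and is selected by
the new list on $y$. Its position is therefore useful for $\nu$.

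The set of useful positions depends only on $\nu$, and so is independent of
$\sigma$. Any $t_j$ given variables of depth $j$ are all marked with
probability at most $A^{-t_j}$. Thus a given term of the original list has
at least $t_j$ marked variables of depth $j$ with probability at most
\[
\binom{2wt}{t_j}A^{-t_j}\le\Bigl(\frac{2ew}{A}\Bigr)^{t_j}.
\]
By a union bound over the useful positions and Lemma~\ref{lem:useful}, the
probability in \eqref{eq:step} is at most
$(2/\eta)^{qt_j}(2ew/A)^{t_j}\le\theta^{t_j}$.

\paragraph{Summary.} By \eqref{eq:params}, we always have
$X_c\le2wt<t_c$. So if $X_0\ge t_0$, the event in \eqref{eq:step} occurs
for some $j<c$. Since $q^j\ge j+1$ and $\theta\le1/2$,
\[
\P(X_0\ge t)\le\sum_{j\ge0}\theta^{(j+1)t}\le2\theta^t .
\]
This proves Lemma~\ref{lem:find}. \qed

\subsection{Proof of Lemma \ref{lem:switch}}

Fix an order on the terms of $\varphi$ and on the variables within each
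term. Given the cut $R$, the {\em canonical decision tree} repeats the
following step. It finds the first term not falsified by the variables set
so far. If there is none, it outputs $0$. If all variables of this term are
set, it outputs $1$. Otherwise it queries all the unset variables of the
term, which we call a {\em block}.

The {\em pattern} of a root-to-leaf path records, for each query, the
position of the variable in its term, whether it ends a block, and the
answer. At most $(4w)^t$ patterns have $t$ queries. We will show that for
each such pattern $P$,
\begin{equation}\label{eq:pattern}
\P(\text{the canonical tree has a path with pattern }P)
\le 3\cdot2^t(32w)^{-t}.
\end{equation}
The lemma then follows, since
$\sum_{t>w}3(8w)^t(32w)^{-t}=4^{-w}$.

\paragraph{A list attached to the pattern.} Suppose $P$ has $J$ blocks.
Given a sequence $(\tau_1,\dots,\tau_J)$ of terms of $\varphi$, the
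positions recorded in $P$ pick out a set $Q_i$ of variables of each
$\tau_i$, and $P$ assigns an answer to each of these variables. Write
$Q_{<i}=Q_1\cup\dots\cup Q_{i-1}$ and $Q=Q_1\cup\dots\cup Q_J$. Call the
sequence {\em admissible} if the recorded positions exist, the $t$ variables
they pick out are distinct, and no $\tau_i$ is falsified by the answers on
$Q_{<i}$.

The {\em combined term} of an admissible sequence is the conjunction, over
all $i$, of the literals of $\tau_i$ on variables outside $Q_{<i}$. It has
width at most $wt$ and contains every variable of $Q$. Discard the
contradictory conjunctions, and list the others in the lexicographic order
of their sequences. This list depends only on $\varphi$ and $P$. If it
selects an entry on a string $\tilde x$, let $Q(\tilde x)$ be the set $Q$
of that entry.

\paragraph{The list recovers the path.} Let $\tilde x$ agree with the cut
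outside $F$ and consist of fresh uniform bits on $F$. Let $\mathcal A$ be
the event that $Q(\tilde x)$ is defined and contained in $F$.

Suppose the canonical tree for $R$ has a path with pattern $P$, and let
$\tau_1,\dots,\tau_J$ be the terms that produce its blocks
$Q_1,\dots,Q_J\subseteq F$. This sequence is admissible. With probability
$2^{-t}$ given $R$, the string $\tilde x$ satisfies the literals of
$\tau_i$ on $Q_i$ for every $i$. Assume that it does. Any other literal of
$\tau_i$ outside $Q_{<i}$ is set to true by the cut, so $\tilde x$
satisfies the combined term.

No earlier entry of the list is satisfied. Indeed, let
$(\tau'_1,\dots,\tau'_J)$ be an earlier admissible sequence, first differing
at index $i$. It has the same set $Q_{<i}$, with the same answers, and
$\tau'_i$ precedes $\tau_i$ in $\varphi$. The canonical tree passed over
$\tau'_i$, so this term is falsified either by those answers or by the cut.
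Admissibility excludes the first case. In the second case, the false
literal is on a variable outside $F$, and hence outside $Q_{<i}$. It
therefore belongs to the combined term of the earlier sequence, and it is
false on $\tilde x$. Thus $Q(\tilde x)=Q\subseteq F$, and we have shown
\begin{equation}\label{eq:recover}
\P(\text{the canonical tree has a path with pattern }P)\le2^t\,\P(\mathcal A).
\end{equation}

\paragraph{Control of $\P(\mathcal A)$.} Call a variable {\em upper} if its
depth is less than $\ell$, and {\em lower} otherwise. By the definition of
the cut, the following three objects are independent:
\begin{enumerate}
\item the sets $T'_v$, which are independent uniform subsets of density $p$;
\item the upper part of $\tilde x$, which is uniform;
\item the lower part of $\tilde x$, together with the pointers at depths at
least $\ell$.
\end{enumerate}
The third is distributed as the visible string and the pointers of the
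$(c,A)$-forest rooted at the nodes of depth $\ell$. This is because putting
a fresh uniform bit in the marked variable of such a node amounts to giving
the node a fresh uniform value.

On $\mathcal A$, the set $Q(\tilde x)$ contains either at least $t/2$ free
upper variables or at least $t/2$ marked variables of depth $\ell$. For the
first case, condition on $\tilde x$. All the upper variables of
$Q(\tilde x)$ must be free, and any $i$ given upper variables are all free
with probability at most $p^i$. So this case has probability at most
$p^{t/2}$. For the second case, condition on the upper part of $\tilde x$
and substitute it into the list. Lemma~\ref{lem:find}, applied to the lower
forest with $\lceil t/2\rceil$ in place of $t$, bounds the probability by
$2\theta^{t/2}$. Therefore
\[
\P(\mathcal A)\le p^{t/2}+2\theta^{t/2}\le3(32w)^{-t}.
\]
Together with \eqref{eq:recover}, this gives \eqref{eq:pattern}. \qed

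\section{The Algorithm}\label{sec:alg}

\subsection{Decoding in place}

We now prove Theorem~\ref{thm:decode}. Let $H_j$ be the Hadamard transform
on the $n$ qubits of the coordinate $z_j$, and let $\omega$ have level
$j<h$. On each $j$-line, $\lambda_\omega$ is the linear form given by the
shift of that line. Hence $H_jD_{\lambda_\omega}H_j$ is the permutation
matrix of $\pi_\omega$. Since
$a_\omega=\kappa_\omega+g_\omega\circ\pi_\omega$, we obtain
\begin{equation}\label{eq:identity}
D_{a_\omega}=D_{\kappa_\omega}\,(H_jD_{\lambda_\omega}H_j)\,D_{g_\omega}\,
(H_jD_{\lambda_\omega}H_j).
\end{equation}
This is an identity between operators on $m$ qubits. No shift is ever
written into a register, which is why no clean workspace is needed.
Accordingly, we set $U_\omega=D_{a_\omega}$ at level $h$, and define
\begin{equation}\label{eq:rec}
U_\omega=U_{\omega0}\,(H_jU_{\omega1}H_j)\,D_{g_\omega}\,
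(H_jU_{\omega1}H_j)
\end{equation}
at each level $j<h$. The decoder is $U=U_1U_2\cdots U_r$.

\paragraph{Accuracy.} Let $\|X\|$ be $2^{-m}$ times the sum of the singular
values of $X$. This norm is unitarily invariant and dominates
$2^{-m}|\Tr X|$. A noise symbol changes a bit with probability $\eta/2$, so
$\E\|D_{\mathcal N(a)}-D_a\|=\eta$ for every array $a$. Let $\epsilon_j$ be
the largest value of $\E\|U_\omega-D_{a_\omega}\|$ at level $j$. Comparing
\eqref{eq:identity} with \eqref{eq:rec} one factor at a time gives
$\epsilon_j\le3(\epsilon_{j+1}+\eta)$. Since $\epsilon_h=0$, we get
$\epsilon_0\le\frac32\,3^h\eta$. Finally
$D_\beta=D_{a_1}\cdots D_{a_r}$ and $3^h\le n^{1.6}$, so
\[
\E\|U-D_\beta\|\le r\epsilon_0\le6(\log n+2)\,n^{-1.4}\le1/n .
\]

\paragraph{The decoder is a word.} It remains to replace the partial
transforms $H_j$ by the full transform $H$. On two qubits, if $\mathsf h$ is
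the one-qubit Hadamard gate and $\mathrm{CZ}=\mathrm{diag}(1,1,1,-1)$,
direct multiplication gives
\[
\bigl(\mathrm{CZ}\,(\mathsf h\otimes\mathsf h)\bigr)^3=\mathrm{SWAP}.
\]
As $n$ is even, we can pair up the qubits outside the coordinate $z_j$. Let
$G_j$ apply $\mathrm{CZ}$ to each pair, and let $\Sigma_j$ swap each pair.
Then $G_j$ is a diagonal sign matrix and
$(G_jH)^3=H_j\Sigma_j=\Sigma_jH_j$. Thus
\[
H_jXH_j=(G_jH)^3\,(\Sigma_jX\Sigma_j)\,(G_jH)^3 .
\]
Conjugation by $\Sigma_j$ fixes $H$ and permutes the entries of a diagonal
matrix. So if $X$ is a word of length $\ell$, then $H_jXH_j$ is a word of
length $\ell+6$. Also, for any published array $g$, the matrix
$D_g=D_gH\,D_0H$ is a word of length $2$.

By \eqref{eq:rec}, each $U_\omega$ at level $j$ is therefore a word of
length $k_j$, where $k_h=2$ and $k_j=3k_{j+1}+14$. This gives
$k_0=3^{h+2}-7$, and $U$ is a word of length $rk_0$. The proof of
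Theorem~\ref{thm:decode}, and hence of Theorem~\ref{thm:main}, is complete.
\qed

\subsection{Running it with one clean qubit}\label{sec:circuit}

We recall the standard trace test \cite{KL}, and check that its oracle
calls need no additional clean qubits. Let
$M=D_{f_1}H\cdots D_{f_k}H$. Apply $\mathsf h$ to the clean qubit, apply
$M$ to $m$ maximally mixed qubits controlled on the clean one, apply
$\mathsf h$ again, and measure. The outcome is $1$ with probability
$(1-\Phi)/2$.

Controlled Hadamard gates act on two qubits. To implement a controlled
$D_f$, take one more maximally mixed qubit as the target of the oracle gate
$|z,t\rangle\mapsto|z,t+f(z)\rangle$. Apply $\mathrm{CZ}$ between the
control and the target, then the oracle gate, then both again. If the
control bit is $\alpha$, this restores $t$ and produces the phase
$(-1)^{\alpha t+\alpha(t+f(z))}=(-1)^{\alpha f(z)}$. The whole test uses
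$2k$ oracle calls.

\section{Discussion}\label{sec:disc}

One clean qubit cannot solve Forrelation, and it hardly notices any single
oracle bit. Relative to an oracle, it still escapes every level of the
polynomial hierarchy.

Several questions remain. First, for $h=\lfloor\log n\rfloor$ and constant
depth, our size bound is $\exp(m^{\Omega(\log m)})$. This suffices for the
separation, but is far from the bound $\exp(2^{\Omega(m)})$ that \cite{RT}
gives for Forrelation. We do not know whether a $\DQC$ problem can be that
hard. Second, our number of queries must tend to infinity. Does a single
constant $k$ place cyclic Forrelation outside $\PH$? Third, the noise makes
our algorithm slightly inexact. With $\eta=0$ the decoder equals $D_\beta$
exactly, but Lemma~\ref{lem:useful} gives no bound, and we have not proved
hardness in that case.

\section{Appendix: Proof of Theorem \ref{thm:oracle}}

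We use the standard device of an oracle that answers $\NP$ questions about
itself, in the form used in \cite{AIK}. Take $n_0$ large enough that
$k\le n^2$ for all $n\ge n_0$ and $h\le\log n$.

\paragraph{Layout of the oracle.} For each even $n\ge n_0$, the oracle
stores a tuple $f^{(n)}=(f_1,\dots,f_k)$ with the parameters of
Theorem~\ref{thm:main} for $h=h(n)$. If $|y|=2(n^3+i)$ with $1\le i\le k$,
then $O(y)$ is the value of $f_i$ on the first $m$ bits of $y$. These
lengths are distinct for distinct pairs $(n,i)$. On all other even lengths,
$O$ vanishes.

For $y$ of odd length, let $O(y)=1$ exactly when $y$ is a padded description
of a nondeterministic oracle machine and an input that the machine accepts,
with oracle $O$, in fewer than $\sqrt{|y|}$ steps. Such a computation only
queries strings shorter than $\sqrt{|y|}$, so this defines $O$ by induction
on length. One query of polynomial length decides any language in $\NP^O$.
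Hence $\Pc^O=\NP^O=\PH^O$, whichever tuples are stored.

Every stored tuple will satisfy $|\Phi(f^{(n)})|\ge1/2$. Let
\[
\mathcal L=\{1^n:\ n\ge n_0\text{ is even and }\Phi(f^{(n)})\le-1/2\}.
\]
The circuit of Section~\ref{sec:circuit} decides $\mathcal L$ with error at
most $1/4$ and $2k=O(h3^h)$ queries. It selects $f_i$ by the length of the
query. The oracle ignores the bits after the first $m$, so maximally mixed
qubits can supply them.

\paragraph{Machines as circuits.} Fix $n$ and all tuples except $f^{(n)}$.
We claim that for each constant $j$, the bits $O(y)$ with $|y|\le n^{2^j}$
are computed from $f^{(n)}$ by a circuit of depth $2j$ and size
$2^{O(n^{2^j})}$. For $j=0$ these bits are constants, since $f^{(n)}$ is
stored at lengths greater than $n$. Let $j\ge1$. If $|y|$ is even, then
$O(y)$ is a constant or a bit of $f^{(n)}$. If $|y|$ is odd, then $O(y)$ is
an OR, over the $2^{O(\sqrt{|y|})}$ accepting sequences of binary guesses
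and oracle answers, of an AND that checks those answers. The answers
concern strings of length at most $n^{2^{j-1}}$, so the claim follows by
induction.

In the same way, the output on $1^n$ of a fixed deterministic
polynomial-time oracle machine is computed from $f^{(n)}$ by a circuit of
constant depth and size $2^{n^{O(1)}}$. The constants depend only on the
machine. As $h(n)\to\infty$, this circuit obeys \eqref{eq:size} for all
large $n$.

\paragraph{Diagonalization.} Start with all stored functions equal to zero.
Then $\Phi(f^{(n)})=1$, because $k$ is even. Enumerate the clocked
deterministic polynomial-time oracle machines. For the next machine, choose
an even $n\ge n_0$ that exceeds all input lengths and running times from
earlier stages, and is large enough that the corresponding circuit $C$
obeys \eqref{eq:size}.

By Theorem~\ref{thm:main}(a) and Markov's inequality,
$(-1)^b\Phi\ge1/2$ holds with probability at least $1-2/n$ under $\mu_b$.
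Suppose that, for both values of $b$, the circuit $C$ returned $b$ on every
tuple with $(-1)^b\Phi\ge1/2$. It would then distinguish $\mu_0$ from
$\mu_1$ with advantage at least $1-4/n$, contradicting
Theorem~\ref{thm:main}(b). So there is a tuple with $|\Phi|\ge1/2$ on which
the machine gives the wrong answer for $1^n$. Store it as $f^{(n)}$. This
does not change $O$ on strings of length at most $n$, so the earlier stages
are unaffected. In the limit, $\mathcal L\notin\Pc^O=\PH^O$. \qed

\end{document}
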